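# Crystallization of quantum ground states with finite-range pair interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can identical quantum particles that interact only over a finite distance form a crystal? For every Bravais lattice in dimension $d\ge2$, for instance the face-centered cubic lattice, we describe a class of translation-invariant pair potentials of finite range for which they do. On a commensurate torus the ground state of $N$ bosons or fermions is a single crystal without defects. The mean square distance of a particle from its lattice site is at most $C\hbar$, uniformly in $N$. The potentials have convex wells with impenetrable walls and are not rotation invariant. The proof rests on an estimate of the zero-point energy of an arbitrary defective structure, including dislocation networks, with an error proportional to the number of defects.

## 1 Introduction

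The atoms of a solid do not come to rest at zero temperature. Their zero-point motion can prevent crystallization altogether, as it does for helium at ordinary pressure. An explanation of crystalline order must therefore deal with the ground states of

$$H=-\frac{\hbar^2}{2}\sum_{i=1}^N\Delta_{y_i}+\sum_{i<j}V(y_i-y_j).\tag{1.1}$$

The problem is to find interactions for which these states are periodically ordered when $V$ and $\hbar>0$ are fixed and $N\to\infty$.

The classical case $\hbar=0$ has a substantial theory, reviewed in [BlLe]. Planar results include [HR, Th] and, recently, the universal optimality of the triangular lattice [OAI]. In three dimensions Sütő [Su] treated delocalized potentials. Flatley and Theil [FT] proved face-centered cubic (fcc) crystallization for localized two- and three-body potentials, and they name quantum mechanical energies as one of the two natural generalizations of their problem.

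Much less is known for $\hbar>0$. Brascamp and Lieb [BL75] proved crystallization of the one-dimensional quantum jellium at low density, and Jansen and Jung [JJ] extended this to all densities. Both results use the confining one-dimensional Coulomb force. In the theory of anharmonic crystals [BLL, KP] each particle is assigned to a lattice site in advance. For classical models at positive temperature, order has been established in the presence of local defects [HMR], and of dislocations in a model posed on a fixed lattice [GT]. We know of no earlier proof of crystallization for (1.1) in dimension $d\ge2$ with an interaction of finite range.

Let $\mathcal L\subset\mathbb R^d$ be a Bravais lattice and $\mathcal B$ the set of its nonzero vectors of length less than $R$. An admissible potential (Definition 2.1) has a hard core and range $R$. Around each $b\in\mathcal B$ it has a well of radius $\delta$ with profile $w_b-D$. Two particles are *bonded* if their relative position lies in a well. A particle is a *defect* if one of its wells is empty, and $\partial X$ denotes the set of defects.

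Zero-point motion deforms the lattice by a matrix $F$ close to the identity. A configuration of $N=L^d$ points on the torus $\mathbb R^d/LF\mathcal L$ is called *crystalline* if its points can be indexed by $k\in T_L=\mathcal L/L\mathcal L$ so that

$$y_k=Fk+a+u_k,\qquad\sum_ku_k=0,\qquad|Fb-b+u_{k+b}-u_k|<\delta\quad(b\in\mathcal B).\tag{1.2}$$

On the torus $V$ is periodized. Brackets denote expectations with respect to $|\Psi|^2$.

**Theorem 1.1 (Main theorem).** *Let $d\ge2$ and fix $\mathcal L$ and the profiles $w_b$. There are constants $D_0,L_0,C,c>0$, and for each $\hbar\in(0,1]$ a matrix $F$, with the following property. Let $V$ be admissible with depth $D\ge D_0$, let $L\ge L_0$ be an integer, and consider $N=L^d$ particles on $\mathbb R^d/LF\mathcal L$.*

1. *$H$ has a unique symmetric and a unique antisymmetric ground state. They have the same modulus and the same energy $E_L=\inf\operatorname{spec}H$.*

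2. *These states are supported on crystalline configurations, and*
$$\Big\langle\frac1N\sum_k|u_k|^2\Big\rangle\le C\hbar.\tag{1.3}$$
*For every $p$ with $p\cdot F\mathcal L\subset2\pi\mathbb Z$,*
$$\Big\langle\Big|\frac1N\sum_je^{ip\cdot y_j}\Big|^2\Big\rangle\ge1-C\hbar|p|^2.\tag{1.4}$$

3. *Every normalized wave function, whatever its symmetry, satisfies*
$$\langle\Psi,H\Psi\rangle\ge E_L+\frac D4\langle\#\partial X\rangle+c\,\mathbb P_\Psi(y\text{ is not crystalline}).\tag{1.5}$$

*If $\mathcal L$ is the fcc lattice and $V$ has cubic symmetry, then $F$ is a multiple of the identity.*

For small $\hbar$, inequality (1.4) is positional long-range order: the Bragg peaks have almost full intensity, however large $N$ is. The crystal also determines the energy of free particles, as in [FT, Theorem 1.1].

**Theorem 1.2 (Free boundary conditions).** *Under the same assumptions the limit $e_*=\lim E_L/L^d$ exists. For any number $N\ge1$ of particles in $\mathbb R^d$ and every normalized $\Psi$,*
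$$\langle\Psi,H\Psi\rangle\ge Ne_*+\frac D4\langle\#\partial X\rangle>Ne_*.$$
*The bosonic and the fermionic ground state energies are at most $Ne_*+CDN^{1-1/d}$.*

The quantum problem differs from the classical one in three respects.

1. The energy $e_*$ is not explicit. A semiclassical expansion of finite order leaves an error proportional to $N$, which is larger than the cost of a dilute network of dislocations.
2. Zero-point energy is carried by gapless phonons and is not a local function of the bond structure.
3. Cutting a dislocated crystal into simply connected pieces changes the zero-point energy in proportion to the area of the cuts. A dislocation only loses bonds in proportion to its length.

Our results fall short of the full quantum crystallization conjecture in two ways: the wells have infinite walls, and $V$ is not rotation invariant. Section 2.1 explains where each restriction is used.

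### 1.1 Outline of the proof of Theorem 1.1

The walls split the configuration space into components, each with a fixed bond graph. On the crystalline component the potential is convex, and (1.3) follows from the Brascamp–Lieb inequalities, as in [BL75, BLL]. The task is to show that this component has the lowest energy.

In Section 3 we attach to each particle $x$ its *depth* $n(x)$, the radius up to which the bond graph around $x$ is a copy of the lattice. In Section 4 we give every bond an adjustable rest vector and minimize over these vectors. This lowers the energy and removes the mean force from every bond, so dislocations no longer produce a long-range mean stress.

Section 5 contains the central estimate, Theorem 5.1. The relaxed energy of any bond graph equals a bulk term, up to an error
$$C\sum_x(1+n(x))^{-d-1/2}.$$
The exponent exceeds $d$, so the error is bounded by the number of defects and a finite-size term. To prove this we pin the displacement and release the pinning one length scale at a time. At scale $r$ each particle contributes $O(r^{-d-1})$. A coupling argument shows that the contribution is almost independent of the graph unless a defect is nearby. Section 6 completes the proof.

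Treating scales one at a time is the usual idea of the renormalization group. Coupling two convex systems through a common noise follows Funaki and Spohn [FS], although we couple ground state diffusions in place of Langevin dynamics. The moment bound in Lemma 4.1 is of Agmon type [Ag].

Constants $C,c$ may depend on the lattice and the well profiles. They never depend on $D$, $\hbar\in(0,1]$, $N$, $L$ or the bond graph.

## 2 Admissible potentials

Let $b_1,\dots,b_d$ be a basis of $\mathcal L$. For $k=\sum k_ib_i$ put $\|k\|=\max|k_i|$, and let $\Lambda_n=\{k\in\mathcal L:\|k\|\le n\}$. Fix $R>\max|b_i|$ which is not the length of a lattice vector, and fix $0<\rho<\min_{k\ne0}|k|$. Let $\mathcal B_+\subset\mathcal B$ contain one vector of each pair $\pm b$, including $b_1,\dots,b_d$. Put $\beta=\max_{b\in\mathcal B}\|b\|$, and let $B_\delta$ be the open ball of radius $\delta$ about the origin.

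We fix $\delta$ so small that the following hold.

- The sets $b+B_\delta$, $b\in\mathcal B$, have disjoint closures in $\{\rho<|x|<R\}$, and $(d\beta+4)\delta<\rho$.
- If $|Fb_i-b_i|<\delta$ for all $i$, then $|F-\mathrm{Id}|\le\frac12$ and $|\det F-1|\le\frac15$.
- One has
$$d\delta\|k\|\le\tfrac12|k|\quad(k\in\mathcal L),\qquad|k|-d\delta\|k\|\ge R\quad(k\in\mathcal L\setminus\mathcal B,\ k\neq0).\tag{2.1}$$

**Definition 2.1 (Admissible potentials).** An even continuous function $V:\mathbb R^d\to(-\infty,+\infty]$ is admissible with depth $D$ and profiles $w_b$ if it has these properties.

1. $V(x)=+\infty$ for $|x|\le\rho$, and $V(x)=0$ for $|x|\ge R$.
2. $V(b+z)=w_b(z)-D$ for $b\in\mathcal B$ and $z\in B_\delta$. Here $w_b\ge0$ is smooth, $w_b(z)\to\infty$ as $|z|\to\delta$, and for some constant $K$
$$\nabla^2w_b\ge\mathrm{Id},\qquad|\nabla w_b|\le K(1+w_b)^{5/4},\qquad|\nabla^2w_b|\le K(1+w_b)^{3/2}.\tag{2.2}$$
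3. $V\ge0$ outside the wells.

We extend $w_b$ by $+\infty$ outside $B_\delta$. The operator $H$ is the Friedrichs extension from $C_c^\infty(\Omega)$, where $\Omega$ is the open set of configurations with finite potential energy.

### 2.1 Discussion

For the fcc lattice with nearest neighbor distance 1 one can take $\rho=1/2$, $R=6/5$ and twelve wells with $w_b(z)=(1-|z|^2/\delta^2)^{-4}$. No symmetry of an individual well is required. In particular, zero-point motion may change both the volume and the shape of the unit cell.

The walls do not exclude defects. Vacancies, cracks and grain boundaries have finite energy. So do dislocation lines of any length, provided their cores are hollow with radius of order $1/\delta$. All of them compete with the perfect crystal in Theorem 1.1. Interlocking hard bodies were used to enforce local order in a classical model in [BLRW].

The walls do exclude tunnelling between different bond graphs, and with it the exchange of particles. This is why bosons and fermions have the same energy. Convexity of the wells is used throughout Section 4, and it is incompatible with rotation invariance. We expect the conclusion to hold for finite barriers and radial potentials, but we do not prove this.

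### 2.2 Results concerning admissible potentials

For a continuous convex function $U:\mathbb R^n\to(-\infty,+\infty]$ that is bounded below, let $E(U)$ be the bottom of the spectrum of $-\frac{\hbar^2}2\Delta+U$ on $\{U<\infty\}$, with Dirichlet conditions. We put $E(U)=\infty$ if this set is empty.

**Proposition 2.2 (Brascamp and Lieb [BL76, Sections 4–6]).**

(a) *If $U_\xi(u)$ is jointly convex in $(u,\xi)$, then $E(U_\xi)$ is convex in $\xi$.*

(b) *Suppose $U-\frac12u\cdot Au$ is convex for a positive definite matrix $A$, and $U\not\equiv\infty$. Then there is a unique positive ground state $\psi=e^{-S/\hbar}$, the function $S-\frac12u\cdot A^{1/2}u$ is convex, and for every vector $\ell$*
$$\operatorname{Var}_{\psi^2}(\ell\cdot u)\le\frac\hbar2\,\ell\cdot A^{-1/2}\ell.\tag{2.3}$$

(c) *If in addition $U$ is smooth with bounded Hessian, then so is $S$.*

The derivation of this form of their results is recalled in the appendix.

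**Lemma 2.3 (Regularization).** *Let $|\sigma|\le\Sigma$, and let $v(z)=w_b(z)-\sigma\cdot z-\min_{z'}(w_b(z')-\sigma\cdot z')$. There are smooth functions $v^\lambda:\mathbb R^d\to[0,\infty)$, $0<\lambda\le1$, which increase to $v$ as $\lambda\downarrow0$ and satisfy*
$$\min v^\lambda=0,\quad\tfrac12\le\nabla^2v^\lambda\le\lambda^{-1},\quad|\nabla v^\lambda|\le K'(1+v^\lambda)^{5/4},\quad|\nabla^2v^\lambda|\le K'(1+v^\lambda)^{3/2}.\tag{2.4}$$
*The constant $K'$ depends only on $w_b$ and $\Sigma$.*

*Proof.* Since $1+v\ge c(1+w_b)$, the function $v$ satisfies (2.2) with some constant $K'$. Let $v^\lambda(z)=\min_{z'}\{v(z')+|z-z'|^2/2\lambda\}$. The minimizer is $Jz$, where $J$ is the inverse of the diffeomorphism $\mathrm{id}+\lambda\nabla v:B_\delta\to\mathbb R^d$. One has
$$v(Jz)\le v^\lambda(z),\qquad\nabla v^\lambda(z)=\nabla v(Jz),\qquad\nabla^2v^\lambda(z)=\big(\nabla^2v(Jz)^{-1}+\lambda\big)^{-1},$$
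and (2.4) follows. ∎

## 3 Discrete reference configurations

**Definition 3.1 (Bond graphs).** A bond graph $G$ is a finite nonempty set $X$ with partially defined injections $\tau_b$, $b\in\mathcal B$, such that $\tau_{-b}=\tau_b^{-1}$. Its edges of type $b\in\mathcal B_+$ are the pairs $e=(x,b)$ for which $\tau_bx$ is defined. They form the set $\mathcal S_b$, and $\mathcal S=\bigcup_b\mathcal S_b$. We write $\nabla_eu=u_{\tau_bx}-u_x$. The set $\partial X$ consists of those $x$ for which some $\tau_bx$ is undefined.

In sums over edges, $b$ always denotes the type of $e$.

**Definition 3.2 (Charts and depth).** A chart of radius $n\ge1$ at $x$ is an injective map $\phi:\Lambda_n\to X\setminus\partial X$ with $\phi(0)=x$ and $\tau_b\phi(k)=\phi(k+b)$ whenever $k,k+b\in\Lambda_n$. The depth $n(x)$ is the largest radius of a chart at $x$, or $0$ if there is none. We put
$$\omega(G)=\sum_{x\in X}(1+n(x))^{-d-1/2}.$$

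A chart is unique, since $\phi(k)=\tau_{b_1}^{k_1}\cdots\tau_{b_d}^{k_d}x$. We write $x+k$ for $\phi(k)$. Clearly $n(x+k)\ge n(x)-\|k\|$ and $\#\partial X\le\omega(G)$. The set $T_L$ is a bond graph with $\omega(T_L)\le CL^{-1/2}$.

Now consider particles in $\mathbb R^d/\Gamma$. Either $\Gamma=LF\mathcal L$, with $|Fb_i-b_i|<\delta$ and $L\ge L_0$, or $\Gamma=\{0\}$, in which case we put $L=\infty$. A configuration $y\in\Omega$ defines a bond graph on $X=\{1,\dots,N\}$ by the rule
$$\tau_bx=x'\quad\text{if}\quad y_{x'}-y_x\equiv b+\eta\pmod\Gamma\ \text{ for some }\eta\in B_\delta.$$
We call $\eta=\eta_{x,b}$ the *residual* of the bond. Each well holds at most one particle because $2\delta<\rho$. The graph is constant on each component of $\Omega$, because $V=\infty$ on the boundary of the wells.

**Proposition 3.3.** *Let $y\in\Omega$ have bond graph $G$.*

(a) $\omega(G)\le C\,\#\partial X+CNL^{-d-1/2}$.

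(b) *There is a matrix $A=A(y)$ such that $\big|\sum_{e\in\mathcal S_b}\eta_e-Ab\big|\le C\,\#\partial X$ for all $b\in\mathcal B_+$.*

(c) *On the torus, suppose that $N=L^d$ and $\partial X=\emptyset$. Then there is a matrix $F'$, constant on the component of $y$, with*
$$\frac1N\sum_{e\in\mathcal S_b}\eta_e=F'b-b\qquad(b\in\mathcal B_+).$$
*Either $F'=F$ and $y$ is crystalline, or $|F'-F|\ge c/L$.*

*Proof.* See the appendix. ∎

We also need a converse. Let $y_k\in\mathbb R^d$ be indexed by a set $Y\subset\mathcal L$ in which any two points $k,k'$ are joined by a path of at most $d\|k-k'\|$ steps $\pm b_i$. Suppose that $y_{k+b}-y_k\in b+B_\delta$ whenever $k,k+b\in Y$. Then (2.1) gives
$$|y_k-y_{k'}|\ge R\qquad\text{if }k-k'\notin\mathcal B\cup\{0\},\tag{3.1}$$
so only bonded pairs interact.

## 4 Fluctuation bounds

In this section $v_b$, $b\in\mathcal B_+$, are functions satisfying (2.4), and $\mu\in(0,1]$ is an auxiliary mass. Constants depend on $K'$ but not on $\lambda$ or $\mu$.

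Let $G$ be a bond graph, $u\in(\mathbb R^d)^X$ and $r_j=2^j$. Put $X_0=X$ and $\bar u_0=u$. For $j\ge1$ put
$$X_j=\{x+k:\ n(x)\ge2r_j,\ k\in\Lambda_{r_j}\},\qquad\bar u_j(x)=\frac1{\#\Lambda_{r_j}}\sum_{k\in\Lambda_{r_j}}u_{x+k}\quad(x\in X_j).$$
The pinning energy at scale $r_j$ is
$$Q_j(u)=r_j^{-2}\sum_{x\in X_j}|\bar u_j(x)|^2.$$
It vanishes for large $j$. For $\xi\in(\mathbb R^d)^{\mathcal S}$ we consider
$$U(u)=\sum_{e\in\mathcal S}v_b(\eta_e)+Q(u)+\mu|u|^2,\qquad\eta_e=\kappa\nabla_eu+\xi_e.\tag{4.1}$$

The parameters $\kappa$ and $Q$ pass through a sequence of stages. In each stage $s$ runs from $0$ to $1$, and each stage has a scale $r$.

- *Initial stage:* $\kappa=s$, $Q=Q_0$, $r=1$.
- *Stage $j\ge0$:* $\kappa=1$, $Q=(1-s)Q_j+sQ_{j+1}$, $r=r_j$.

Let $f_e=\nabla v_b(\eta_e)$. Then $\partial_sU=\sum_xO_x$, where
$$O_x=\sum_{b:\,(x,b)\in\mathcal S}f_{x,b}\cdot\nabla_{(x,b)}u$$
in the initial stage, and
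$$O_x=1_{X_{j+1}}(x)\,r_{j+1}^{-2}|\bar u_{j+1}(x)|^2-1_{X_j}(x)\,r_j^{-2}|\bar u_j(x)|^2$$
in stage $j$.

Since $\mu>0$, the energy $E(U)$ is a coercive $C^1$ function of $\xi$. **We always choose $\xi$ to be a minimizer.** Let $\psi$ be the corresponding ground state, and let $\langle\cdot\rangle$ denote expectation with respect to $\psi^2$.

**Lemma 4.1 (Equilibrium and moments).** *For all edges $e$, all $x\in X$ and all $p\ge1$,*
$$\langle f_e\rangle=0,\qquad\langle u_x\rangle=0,\qquad\langle v_b(\eta_e)^p\rangle\le C_p.$$

*Proof.* The first identity is $\partial_{\xi_e}E(U)=0$. Together with $\langle\nabla U\rangle=0$ it shows that the gradient of the positive definite form $Q+\mu|\cdot|^2$ vanishes at $\langle u\rangle$. This gives the second identity.

Let $h=-\frac{\hbar^2}2\Delta+U$ and $h'=h-v_b(\eta_e)$, with ground state energies $E$ and $E'$. Let $\psi'$ be the ground state of $h'$. By (2.4) the function $(1+v_b)^{-1/4}$ is Lipschitz, so $v_b\le1$ on a ball of radius $c$. Choose a smooth $\chi$ supported in this ball with $\int\chi^2=1$ and $\int|\nabla\chi|^2\le C$.

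For $\zeta\in\mathbb R^d$, use $\chi(\kappa\nabla_eu+\zeta)\psi'$ as a trial function for the operator in which $\xi_e$ is replaced by $\zeta$. Minimality of $\xi$ gives
$$(E-E')\int\chi^2\psi'^2\,du\le\int\big(\chi^2+\hbar^2|\nabla\chi|^2\big)\psi'^2\,du,$$
where $\chi$ and $\nabla\chi$ are evaluated at $\kappa\nabla_eu+\zeta$. Integration over $\zeta$ yields $E\le E'+C$. Hence
$$h-E\ge v_b(\eta_e)-C.$$

Write $v=v_b(\eta_e)$ and apply this inequality to $\varphi\psi$ with $\varphi=(1+v)^{p/2}$. We have $(\varphi\psi,(h-E)\varphi\psi)=\frac{\hbar^2}2\langle|\nabla\varphi|^2\rangle$, so (2.4) gives
$$\langle(1+v)^{p+1}\rangle\le C_p\langle(1+v)^{p+1/2}\rangle.$$
Both sides are finite because $\psi$ has Gaussian decay. Jensen's inequality now gives the moment bound. ∎

**Lemma 4.2 (Size of the fluctuations).** *If $Q_i$ occurs in $Q$ with coefficient $\theta>0$ and $x\in X_i$, then*
$$\langle|u_x|^2\rangle\le C\theta^{-1/2}r_i,\qquad\langle|\bar u_i(x)|^2\rangle\le C\theta^{-1/2}r_i^{1-d}.$$
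*Consequently, in every stage and for every $x\in X$,*
$$|\langle O_x\rangle|\le C\,(s(1-s))^{-1/2}\,r^{-d-1}.\tag{4.2}$$

*Proof.* The Hessian of $U$ is bounded below by the matrix $A$ with
$$u\cdot Au=\tfrac12\kappa^2\sum_e|\nabla_eu|^2+2Q(u)+2\mu|u|^2.$$
For $i=0$ the two bounds follow directly from (2.3).

Let $i\ge1$, so that $\kappa=1$. Choose $x'$ with $n(x')\ge2r_i$ and $x\in x'+\Lambda_{r_i}$, and put $Z=x'+\Lambda_{2r_i}$. The Poincaré inequality on a cube gives
$$\sum_Z|u|^2\le Cr_i^2\sum_{e\subset Z}|\nabla_eu|^2+C\sum_{x'+\Lambda_{r_i}}|\bar u_i|^2\le C\theta^{-1}r_i^2\,u\cdot Au.$$
For $\ell$ supported in $Z$ it follows that $\ell\cdot A^{-1}\ell\le C\theta^{-1}r_i^2|\ell|^2$. Therefore
$$\ell\cdot A^{-1/2}\ell\le|\ell|\,(\ell\cdot A^{-1}\ell)^{1/2}\le C\theta^{-1/2}r_i|\ell|^2.$$
The components of $u_x$ and $\bar u_i(x)$ have the form $\ell\cdot u$ with $|\ell|^2=1$ and $|\ell|^2\le r_i^{-d}$ respectively. Their means vanish, so (2.3) gives the two bounds.

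In stage $j$ these bounds imply (4.2). In the initial stage we use, in addition, the bound on $\langle|f_e|^2\rangle$ from Lemma 4.1 and (2.4). ∎

We now compare two bond graphs $G$ and $G'$ at the same stage and the same value of $s$. Primes refer to $G'$. Let $x\in X$ and $x'\in X'$ both have depth at least $n\geq1$. We identify both charts with $\Lambda_n$ and put $z_k=u_k-u'_k$.

**Lemma 4.3 (Coupling).** *There is a coupling of $\psi^2$ and $\psi'^2$ such that*
$$\mathbb E\big[z_k\cdot(\partial_kU(u)-\partial_kU'(u'))\big]\le0\qquad\text{for all }k\in\Lambda_n.\tag{4.3}$$

*Proof.* Write $\psi=e^{-S/\hbar}$. The eigenvalue equation reads $\frac12|\nabla S|^2-\frac\hbar2\Delta S=U-E$. By Proposition 2.2 the diffusion
$$du=-\nabla S(u)\,dt+\sqrt\hbar\,dW$$
has a Lipschitz drift, and $\psi^2$ is its invariant density. Differentiating the eigenvalue equation and applying Itô's formula shows that $P=\nabla S(u)$ satisfies
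$$dP=-\nabla U(u)\,dt+\sqrt\hbar\,\nabla^2S\,dW.$$

Start the diffusions for $G$ and $G'$ from their invariant laws. Drive them with the same Brownian motions on $\Lambda_n$ and with independent ones elsewhere. For $k\in\Lambda_n$ the noise cancels in $z_k$, and $\dot z_k=-(P_k-P_k')$. Hence
$$\frac d{dt}\mathbb E[z_k\cdot(P_k-P'_k)]=-\mathbb E|P_k-P_k'|^2-\mathbb E[z_k\cdot(\partial_kU-\partial_kU')].$$
The expectation on the left is bounded in $t$, since both marginal laws are stationary.

Average the joint law over $0\le t\le T$ and take a weak limit point as $T\to\infty$. The integrand in (4.3) grows at most quadratically, and the fixed marginals have all moments. Hence the expectation passes to the limit, and (4.3) holds. ∎

**Proposition 4.4 (Locality).** *Let $\gamma=1/(4d+4)$. There is a constant $n_0$ such that, if $n\ge n_0$ and $r\le n^{1-2\gamma}$,*
$$|\langle O_x\rangle-\langle O_{x'}\rangle'|\le Cn^{-d-1}.$$

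*Proof.* We use the coupling of Lemma 4.3. For large $n_0$, all sites of $\Lambda_{n/2}$ have depth at least $4r$. The edges and pinning terms that involve a site of $\Lambda_{n/3}$ are then exactly those of the lattice, in both graphs. Some $Q_i$ occurs with coefficient at least $\frac12$, so Lemma 4.2 gives
$$\mathbb E|u_k|^2+\mathbb E|u_k'|^2\le Cr\qquad(k\in\Lambda_{n/2}).\tag{4.4}$$

Put
$$\Delta_e=(f_e-f_e')\cdot(\eta_e-\eta_e'),\qquad a_e=K'\big(1+v_b(\eta_e)+v_b(\eta'_e)\big)^{3/2}.$$
By convexity and (2.4), the Hessian of $v_b$ lies between $\frac12$ and $a_e$ on the segment from $\eta_e$ to $\eta'_e$. Thus
$$\Delta_e\ge\tfrac12|\eta_e-\eta'_e|^2,\qquad|f_e-f_e'|^2\le a_e\Delta_e.\tag{4.5}$$
By Lemma 4.1, all moments of $a_e$, $f_e$, $f'_e$ and $\eta_e-\eta_e'$ are bounded. Define
$$I(m)=\sum_{k\in\Lambda_m}\mathbb E\Big[r^{-2}|z_k|^2+\sum_{b\in\mathcal B_+}\Delta_{k,b}\Big].$$
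Then $I(n/3)\le Cn^d$.

Let $q=\lceil(5d+4)/\gamma\rceil$ and $\ell=\lfloor n/(10q+10)\rfloor$. We may assume $\ell\ge10(r+\beta)$. We claim that
$$I(m)\le Cn^{-\gamma}I(m+3\ell)+Cn^{-4d-4}\qquad\text{if }m+3\ell\le n/3.\tag{4.6}$$

To prove this, choose $\chi:\mathcal L\to[0,1]$ equal to $1$ on $\Lambda_{m+\ell}$ and to $0$ outside $\Lambda_{m+2\ell}$, with $|\chi_k-\chi_{k'}|\le\|k-k'\|/\ell$. Multiply (4.3) by $\chi_k$ and sum over $k$. Dropping the nonnegative mass term, and writing $Q(\cdot,\cdot)$ for the bilinear form of $Q$, we get
$$\sum_e\kappa\,\mathbb E\big[(f_e-f'_e)\cdot\nabla_e(\chi z)\big]+2\,\mathbb E\,Q(\chi z,z)\le0.\tag{4.7}$$

*The bond terms.* For $e=(k,b)$ we have $\nabla_e(\chi z)=\chi_k\nabla_ez+(\nabla_e\chi)z_{k+b}$. The vectors $\kappa\nabla_ez$ and $\eta_e-\eta_e'$ differ by a constant, and $\mathbb E(f_e-f'_e)=0$. The first part therefore contributes exactly $\chi_k\mathbb E\Delta_e$. This is where the minimization over $\xi$ is needed.

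For the second part let $M=n^{2\gamma}$ and distinguish the events $a_e\le M$ and $a_e>M$. By (4.4), (4.5) and the moment bounds, for every $p$,
$$\mathbb E\big[|f_e-f'_e||z_{k+b}|\big]\le r\sqrt M\ \mathbb E\big[\Delta_e+r^{-2}|z_{k+b}|^2\big]+C_pM^{-p}\sqrt r.$$
Moreover $|\nabla_e\chi|\le\beta/\ell$ and $r\sqrt M/\ell\le Cn^{-\gamma}$. With $p$ large, the sum of the second parts is bounded by the right side of (4.6).

*The pinning terms.* For each $Q_i$ occurring in $Q$, the cutoff varies by at most $r_i/\ell$ over an averaging box. Hence
$$Q_i(\chi z,z)\ge r_i^{-2}\sum_k\chi_k|\bar z_i(k)|^2-C\,\frac r\ell\,r^{-2}\sum_{\Lambda_{m+3\ell}}|z|^2.$$

Choose $i$ with coefficient at least $\frac12$. It now follows from (4.7) that
$$\sum_{k\in\Lambda_{m+\ell}}\mathbb E\Big[r^{-2}|\bar z_i(k)|^2+\sum_b\Delta_{k,b}\Big]$$
is bounded by the right side of (4.6). If $i=0$, this sum is at least $I(m)$. If $i\ge1$, then $\kappa=1$. Since $\mathbb Ez=0$,
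$$\mathbb E|\nabla_ez|^2\le\mathbb E|\eta_e-\eta_e'|^2\le2\,\mathbb E\Delta_e.$$
The Poincaré inequality
$$\sum_{\Lambda_m}|z-\bar z_i|^2\le Cr^2\sum_{e\subset\Lambda_{m+2r}}|\nabla_ez|^2$$
then shows that the sum is at least $cI(m)$. This proves (4.6).

Applying (4.6) $q$ times gives $I(\ell)\le Cn^{-4d-4}$. In stage $j$, the Cauchy–Schwarz inequality and (4.4) give
$$|\mathbb E(O_x-O_{x'})|\le CI(\ell)^{1/2}.$$
In the initial stage, (4.5) gives, for the edges starting at the origin,
$$\mathbb E|f_e-f'_e|^2\le\mathbb E\big[\sqrt{a_e\Delta_e}\,|f_e-f_e'|\big]\le CI(\ell)^{1/2}.$$
Since $f_e\cdot\nabla_eu-f_e'\cdot\nabla_eu'=(f_e-f'_e)\cdot\nabla_eu+f'_e\cdot\nabla_ez$, we obtain $|\mathbb E(O_x-O_{x'})|\le CI(\ell)^{1/4}$. ∎

## 5 Partitioning of the zero-point energy

### 5.1 The relaxed energy of a bond graph

For $\sigma=(\sigma_b)_{b\in\mathcal B_+}$ with $\sigma_b\in\mathbb R^d$, define
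$$\mathcal R(G,\sigma)=\inf_\xi E\Big(\sum_{e\in\mathcal S}\big[w_b(\nabla_eu+\xi_e)-\sigma_b\cdot(\nabla_eu+\xi_e)\big]\Big).$$
The parameter $\sigma$ will account for the mean forces that the bonds of the perfect crystal carry.

**Theorem 5.1.** *There is a function $g(\sigma)$, depending on $\hbar$, such that for every bond graph $G$ and $|\sigma|\le\Sigma$,*
$$|\mathcal R(G,\sigma)-g(\sigma)\,\#X|\le C_\Sigma\,\omega(G).\tag{5.1}$$

*Proof.* Let $v_b$ and $v_b^\lambda$ be as in Lemma 2.3. The constants subtracted there change $\mathcal R$ by a multiple of $\#X$ that is independent of $G$, up to an error $C\#\partial X\le C\omega(G)$. We may therefore work with $v_b$.

Fix $\lambda$ and $\mu$. Let $\Phi_G=\min_\xi E(U)/\#X$, with $U$ given by (4.1) for the functions $v_b^\lambda$. At the start of the initial stage the particles are independent oscillators, and $\Phi_G$ does not depend on $G$. After finitely many stages $Q=0$. We denote the final value by $\Phi_G^{\lambda,\mu}$.

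In each stage $\Phi_G$ is the minimum of a $C^1$ family over a compact set of $\xi$. It is therefore Lipschitz in $s$, and almost everywhere its derivative is $\sum_x\langle O_x\rangle/\#X$. For two graphs,
$$\frac d{ds}(\Phi_G-\Phi_{G'})=\frac1{\#X\,\#X'}\sum_{x,x'}\big(\langle O_x\rangle-\langle O_{x'}\rangle'\big).$$

Fix $x,x'$ and let $n=\min(n(x),n(x'))$. If $n<n_0$, then by (4.2) this pair contributes at most $C$ over all stages together. If $n\ge n_0$, we use Proposition 4.4 for the stages with $r\le n^{1-2\gamma}$ and (4.2) for the others. The total contribution is at most
$$Cn^{-d-1}\log n+C\sum_{r_j>n^{1-2\gamma}}r_j^{-d-1}\le Cn^{-d-1/2},$$
because $(1-2\gamma)(d+1)=d+\frac12$. Consequently
$$|\Phi^{\lambda,\mu}_G-\Phi^{\lambda,\mu}_{G'}|\le C\Big(\frac{\omega(G)}{\#X}+\frac{\omega(G')}{\#X'}\Big).\tag{5.2}$$

We let first $\lambda\to0$ and then $\mu\to0$. It is checked in the appendix that $\#X\,\Phi_G^{\lambda,\mu}$ converges to the relaxed energy for the functions $v_b$, so (5.2) holds in the limit. Applied to two tori, it shows that the relaxed energy per particle of $T_L$ converges as $L\to\infty$. Taking $G'=T_L$ and letting $L\to\infty$ gives (5.1). ∎

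### 5.2 The renormalized energy per particle

Let $\mathcal Z=(B_\delta)^{\mathcal B_+}$. For $\zeta=(\zeta_b)$ define, on the graph $T_L$,
$$e_L(\zeta)=L^{-d}E\Big(\sum_ew_b(\nabla_eu+\zeta_b)\Big).$$
The homogeneous strains form the linear space $\mathcal H=\{(Ab)_{b\in\mathcal B_+}:A\in\mathbb R^{d\times d}\}$.

**Proposition 5.2.** *The functions $e_L$ converge on $\mathcal Z$ to a function $e$. On $\mathcal H\cap\mathcal Z$ this function has a unique minimizer $\zeta^*=(Fb-b)_b$, and*
$$|e_L(\zeta^*)-e(\zeta^*)|\le CL^{-d-1/2}.\tag{5.3}$$
*There is a vector $\sigma^*\in\mathcal H^\perp$ with $|\sigma^*|\le C$ such that, for all $\zeta\in\mathcal H$ and $\sigma=\sigma^*+\zeta-\zeta^*$,*
$$g(\sigma)+\sigma\cdot\zeta\ge e(\zeta^*)+\tfrac12|\zeta-\zeta^*|^2.\tag{5.4}$$
*In particular, $g(\sigma^*)\ge e(\zeta^*)$.*

*Proof.* On $T_L$ we have $\sum_{e\in\mathcal S_b}\nabla_eu=0$ for each $b$. This has three consequences.

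- Jensen's inequality gives $e_L(\zeta)\ge\sum_bw_b(\zeta_b)$.
- The function $\sum_ew_b(\nabla_eu+\zeta_b)-\frac12L^d|\zeta|^2$ is jointly convex. By Proposition 2.2(a), $e_L-\frac12|\cdot|^2$ is convex.
- The energy in the definition of $\mathcal R(T_L,\sigma)$ is convex in $\xi$ and invariant under translations of $T_L$. Averaging $\xi$ over translations gives
$$g_L(\sigma):=L^{-d}\mathcal R(T_L,\sigma)=\inf_\zeta\big(e_L(\zeta)-\sigma\cdot\zeta\big).\tag{5.5}$$

Product trial functions show that $e_L$ is bounded on compact subsets of $\mathcal Z$, uniformly in $L$ and $\hbar$. By convexity, so are its subgradients. If $\sigma$ is a subgradient of $e_L$ at $\zeta$, then (5.5) and (5.1) give
$$e_L(\zeta)-e_{L'}(\zeta)\le g_L(\sigma)-g_{L'}(\sigma)\le C\big(L^{-d-1/2}+L'^{-d-1/2}\big).$$
Hence $e_L\to e$ at the rate $L^{-d-1/2}$, uniformly on compact subsets of $\mathcal Z$. For fixed $\sigma$ the infimum in (5.5) is attained in a compact subset independent of $L$. Thus
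$$g(\sigma)=\inf_{\zeta'\in\mathcal Z}\big(e(\zeta')-\sigma\cdot\zeta'\big).$$

The function $e$ is strictly convex and tends to $\infty$ at $\partial\mathcal Z$, so $\zeta^*$ exists and is unique. It lies in a compact set independent of $\hbar$, because $\sum_bw_b(\zeta^*_b)\le e(0)\le C$. This gives (5.3).

Since $\zeta^*$ minimizes $e$ on $\mathcal H\cap\mathcal Z$, there is a subgradient $\sigma^*\in\mathcal H^\perp$ of $e$ at $\zeta^*$, and $|\sigma^*|\le C$. With $h'=\zeta'-\zeta^*$,
$$e(\zeta')\ge e(\zeta^*)+\sigma^*\cdot h'+\tfrac12|h'|^2.$$
Put $h=\zeta-\zeta^*\in\mathcal H$. Then
$$e(\zeta')-\sigma\cdot(\zeta'-\zeta)\ge e(\zeta^*)+\tfrac12|h'|^2-h\cdot(h'-h)\ge e(\zeta^*)+\tfrac12|h|^2.$$
Taking the infimum over $\zeta'$ proves (5.4). ∎

This defines the matrix $F$ of Theorem 1.1. By uniqueness, $F$ commutes with every orthogonal map that preserves $\mathcal L$ and $V$. Under cubic symmetry it is therefore a multiple of the identity. We put
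$$e_*=e(\zeta^*)-D\,\#\mathcal B_+,\qquad E_L=L^d\big(e_L(\zeta^*)-D\,\#\mathcal B_+\big).$$
By (5.3),
$$|E_L-L^de_*|\le CL^{-1/2}.\tag{5.6}$$
We shall see that $E_L$ is the ground state energy.

## 6 Proof of Theorem 1.1

The operator $H$ is the direct sum of its restrictions to the components of $\Omega$. It suffices to prove (1.5) for a normalized $\Psi\in C_c^\infty(\Omega)$ supported in one component. Let $G$ be its bond graph.

Pairs that are not bonded have nonnegative energy. We claim that for every $\sigma$
$$\langle\Psi,H\Psi\rangle\ge\mathcal R(G,\sigma)+\sum_e\sigma_b\cdot\langle\eta_e\rangle-D\,\#\mathcal S.\tag{6.1}$$
In $\mathbb R^d$ this follows from the definition of $\mathcal R$, because $\eta_e=\nabla_ey-b$.

On the torus, lift $\Psi$ periodically to $\mathbb R^{dN}$ and multiply it by a smooth cutoff at scale $T$. The result is a finite sum of functions with disjoint supports. On each support $\eta_e=\nabla_ey+\xi_e$, with a constant $\xi_e\in-b+\Gamma$, so the definition of $\mathcal R$ applies to each summand. As $T\to\infty$ the normalized expectations converge to those of $\Psi$, and (6.1) follows.

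Each defect lacks at least one bond, so $\#\mathcal S\le N\,\#\mathcal B_+-\frac12\#\partial X$. For bounded $\sigma$, Theorem 5.1 and Proposition 3.3(a) turn (6.1) into
$$\langle\Psi,H\Psi\rangle\ge N\big(g(\sigma)-D\,\#\mathcal B_+\big)+\sum_e\sigma_b\cdot\langle\eta_e\rangle+\Big(\frac D2-C\Big)\#\partial X-CNL^{-d-1/2}.\tag{6.2}$$

### 6.1 Defect energy

Take $\sigma=\sigma^*$. Since $\sigma^*\in\mathcal H^\perp$, Proposition 3.3(b) gives $|\sum_e\sigma^*_b\cdot\eta_e|\le C\,\#\partial X$. Hence
$$\langle\Psi,H\Psi\rangle\ge Ne_*+\Big(\frac D2-C\Big)\#\partial X-CNL^{-d-1/2}.\tag{6.3}$$
Suppose that $N=L^d$ and $\partial X\neq\emptyset$. If $D_0$ is large, (5.6) and (6.3) give
$$\langle\Psi,H\Psi\rangle\ge E_L+\frac D4\#\partial X+1.$$

### 6.2 Elastic energy

Suppose that $\partial X=\emptyset$ but the component is not crystalline. Let $F'$ be as in Proposition 3.3(c). Put $\zeta_b=F'b-b$ and $\sigma=\sigma^*+\zeta-\zeta^*$. Then $\sum_e\sigma_b\cdot\eta_e=N\sigma\cdot\zeta$ and $|\zeta-\zeta^*|\ge c/L$. By (6.2), (5.4) and (5.6),
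$$\langle\Psi,H\Psi\rangle\ge E_L+cL^{d-2}-CL^{-1/2}\ge E_L+\frac c2$$
for $L\ge L_0$.

### 6.3 The crystalline components

Fix an indexing of the particles by $T_L$. The configurations (1.2) are parametrized bijectively by $a\in\mathbb R^d/\Gamma$ and by $u$ in a bounded convex open subset of $\{\sum u_k=0\}$. Indeed, the residuals determine $u$, and the positions then determine $a$. By (3.1), only bonded pairs interact. On this set, therefore,
$$H=-\frac{\hbar^2}{2N}\Delta_a-\frac{\hbar^2}2\Delta_u+\sum_ew_b(\nabla_eu+\zeta^*_b)-DN\,\#\mathcal B_+.$$
Its lowest eigenvalue is $E_L$ and is simple. The eigenfunction $\psi(u)$ is positive and independent of $a$. By uniqueness, it is invariant under translations of $T_L$. Together with Sections 6.1 and 6.2, this proves (1.5) and shows that $E_L=\inf\operatorname{spec}H$.

Two indexings give the same component if they differ by a translation of $T_L$, and disjoint components otherwise. The ground state space of $H$ is spanned by one copy of $\psi$ on each of these components. The permutation group acts transitively on the copies, with stabilizer $T_L$.

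Translation by $b_i$ consists of $L^{d-1}$ cycles of length $L$. Its sign is $(-1)^{(L-1)L^{d-1}}=1$, since $d\ge2$. All elements of the stabilizer are therefore even. Hence there is exactly one symmetric and one antisymmetric ground state, and they have the same modulus. This proves statement 1.

Translation invariance and $\sum u_k=0$ give $\langle u_k\rangle=0$. Apply (2.3) on the subspace $\{\sum u_k=0\}$, with $u\cdot Au=\sum_k\sum_{i=1}^d|u_{k+b_i}-u_k|^2$. Diagonalizing $A$ by the Fourier transform yields
$$\Big\langle\frac1N\sum_k|u_k|^2\Big\rangle\le\frac{d\hbar}{2L^d}\sum_{q\in(\mathbb Z/L\mathbb Z)^d\setminus\{0\}}\Big(\sum_{i=1}^d4\sin^2\frac{\pi q_i}L\Big)^{-1/2}\le C\hbar,$$
because $|q|^{-1}$ is locally integrable for $d\ge2$. This is (1.3). Finally,
$$\Big|\frac1N\sum_je^{ip\cdot y_j}\Big|^2=\frac1{N^2}\sum_{k,k'}\cos\big(p\cdot(u_k-u_{k'})\big)\ge1-\frac1N\sum_k(p\cdot u_k)^2,$$
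which gives (1.4). ∎

### 6.4 Proof of Theorem 1.2

The limit exists by (5.6). The lower bound is (6.3) with $L=\infty$. It is strict because a particle that maximizes $y_x\cdot b_1$ is always a defect.

For the upper bound let $L=\lceil N^{1/d}\rceil$. Let $Y$ consist of the first $N$ points of $\{k:0\le k_i<L\}$ in lexicographic order. Any two points of $Y$ are joined within $Y$ by a path through their coordinatewise minimum, so (3.1) applies. On the configurations $y_k=Fk+u_k$, $k\in Y$, with all lattice bonds present, only these bonds interact.

The bond graph of $Y$ is a subgraph of $T_L$, and $w_b\ge0$. The bottom of the spectrum on this set is therefore at most
$$L^de_L(\zeta^*)-D\big(N\,\#\mathcal B_+-CL^{d-1}\big)\le Ne_*+CDN^{1-1/d}.$$
An automorphism of the bond graph is a translation of the finite set $Y$, hence the identity. The permuted copies of a trial function thus have disjoint supports. It can be symmetrized or antisymmetrized without changing its energy. ∎

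## 7 Appendix

### Proof of Proposition 2.2

Write $\varphi\in\mathcal C(P)$ if $\varphi(u)e^{u\cdot Pu/2\hbar}$ is log-concave. By [BL76, Theorem 4.3], the operator $e^{t\hbar\Delta/2}$ maps $\mathcal C(P)$ into $\mathcal C((P^{-1}+t)^{-1})$. Multiplication by $e^{-tU/\hbar}$ maps $\mathcal C(P)$ into $\mathcal C(P+tA)$.

By the Trotter formula, the Schrödinger semigroup propagates $P$ according to $\dot P=A-P^2$. It therefore preserves $\mathcal C(A^{1/2})$. Letting $t\to\infty$ shows that $\psi\in\mathcal C(A^{1/2})$, and (2.3) is then the Brascamp–Lieb variance inequality.

The quoted theorem also holds with "log-convex" in place of "log-concave". If $\nabla^2U\le A'$, the same argument gives $\nabla^2S\le A'^{1/2}$. With elliptic regularity this proves (c).

For (a), add $\mu|u|^2$ to the potential. By the Trotter formula and Prékopa's theorem, the matrix element of the semigroup between two Gaussians is log-concave in $\xi$. Its exponential rate as $t\to\infty$ gives the ground state energy, which is therefore convex. Now let $\mu\downarrow0$. ∎

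### Proof of Proposition 3.3

Consider a word of at most $d\beta+4$ maps $\tau_b$ whose labels sum to zero. Wherever it is defined, it moves a particle by less than $\rho$, so it fixes that particle. The sum of the residuals along the word lies in $\Gamma$ and is shorter than $\rho$, so it vanishes. In particular, away from defects the maps $\tau_{b_i}$ commute, and $\tau_b=\prod_i\tau_{b_i}^{k_i}$ for $b=\sum k_ib_i$.

(a) Each $\tau_b$ moves a particle by less than $R$. Suppose there is no defect within distance $C_1n$ of $y_x$, where $C_1$ is a large constant. Then $\phi(k)=\tau_{b_1}^{k_1}\cdots\tau_{b_d}^{k_d}x$ is defined on $\Lambda_n$ and avoids $\partial X$. The relations just proved give $\tau_b\phi(k)=\phi(k+b)$.

For $k\ne k'$ in $\Lambda_n$ we have $y_{\phi(k)}-y_{\phi(k')}\equiv k-k'+h$, with $|h|\le\frac12|k-k'|$ by (2.1). This vector is nonzero and has length at most $Cn$. It is therefore not in $\Gamma$ if $n\le cL$, and then $\phi$ is injective. Hence
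$$1+n(x)\ge c\min\{1+\operatorname{dist}(y_x,y(\partial X)),\,L\}.\tag{7.1}$$
The hard core gives $\sum_x(1+\operatorname{dist}(y_x,y_{x'}))^{-d-1/2}\le C$ for each $x'$. Summing over the defects $x'$ proves (a).

(b) Let $X^\circ=\{x:n(x)\ge\beta\}$. By (7.1) and the hard core, $\#(X\setminus X^\circ)\le C\#\partial X$ if $L_0$ is large. Define $A$ by $Ab_i=\sum_{e\in\mathcal S_{b_i}}\eta_e$.

Fix a monotone lattice path from $0$ to $b=\sum k_ib_i$. For $x\in X^\circ$, the residual $\eta_{x,b}$ is the signed sum of the residuals $\eta_{x+k,b_i}$ along this path. For fixed $k$ the map $x\mapsto x+k$ is injective on $X^\circ$, so
$$\sum_{x\in X^\circ}\eta_{x+k,b_i}=Ab_i+O(\#\partial X).$$
Summing along the path gives (b).

(c) Without defects, the maps $\tau_b$ define an action of $\mathcal L$ on $X$. Take one orbit, with stabilizer $\mathcal L'$. Since the residuals sum to zero around the short words above, the positions in the orbit lift to points $\tilde y_k\in\mathbb R^d$, $k\in\mathcal L$, whose increments are $b$ plus the residuals.

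These increments are $\mathcal L'$-periodic. Hence $\tilde y_k=F'k+u_k$ with $u$ periodic and $F'\mathcal L'\subset\Gamma$. The vector $F'b-b$ is the average of the residuals of type $b$ over the orbit. In particular $|F'b_i-b_i|<\delta$.

Let $p$ be the index of $F'\mathcal L'$ in $\Gamma$. The orbit has $pN\det F/\det F'\ge\frac23pN$ points. So $p=1$, and there is only one orbit. The matrix $F'$ depends continuously on $y$ and belongs to a countable set, so it is constant on components.

If $F'=F$, then $\mathcal L'=L\mathcal L$ and $y$ is crystalline. Otherwise $F'^{-1}FL\mathcal L=\mathcal L'\subset\mathcal L$ shows that $L(F'^{-1}F-\mathrm{Id})b_i$ is a nonzero lattice vector for some $i$. Thus $|F'-F|\ge c/L$. ∎

### Removal of the regularization in Theorem 5.1

Fix $G$ and $\mu>0$, and take $\kappa=1$, $Q=0$. Since $v_b^\lambda\le v_b$, the regularized minimum is at most the minimum with $v_b$.

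For the converse inequality, note that the minimizers $\xi^\lambda$ are bounded. The ground states $\psi^\lambda$ are bounded in $H^1$ and have bounded second moments. Along a subsequence, $\xi^\lambda\to\xi$, and $\psi^\lambda\to\psi$ strongly in $L^2$ and weakly in $H^1$. Let $U$ be the potential formed from $v_b$, $\xi$ and $\mu$. Fatou's lemma gives
$$\int\frac{\hbar^2}2|\nabla\psi|^2+U\psi^2\le\liminf_{\lambda\to0}\ \#X\,\Phi_G^{\lambda,\mu}.$$

It remains to see that $\psi$ belongs to the Dirichlet form domain. Multiply it by $\vartheta(U/M)$, where $\vartheta$ is a smooth cutoff equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. By (2.2) the gradient of this factor is at most $C_G(1+U)^{1/4}$, and it is supported where $U\ge M$. The products have compact support in $\{U<\infty\}$ and converge to $\psi$ in the form norm as $M\to\infty$. This proves convergence as $\lambda\to0$.

Finally, the limit $\mu\downarrow0$ is decreasing. It therefore commutes with the infimum over $\xi$ and over compactly supported trial functions. ∎

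### Notation

1. $\mathcal B$ is the set of bond vectors, and $\mathcal B_+$ contains one of each pair $\pm b$.
2. $\Lambda_n$ is the lattice box of radius $n$, and $T_L=\mathcal L/L\mathcal L$.
3. $\mathcal S$ and $\partial X$ are the edges and the defects of a bond graph (Definition 3.1).
4. $n(x)$ is the depth, and $\omega(G)=\sum_x(1+n(x))^{-d-1/2}$ (Definition 3.2).
5. $Q_j$ is the pinning energy at scale $2^j$ (Section 4).
6. $\mathcal R(G,\sigma)$ is the relaxed energy, and $g(\sigma)$ is its bulk value per particle (Section 5.1).
7. $F$, $\zeta^*$ and $\sigma^*$ describe the equilibrium strain and bond forces (Proposition 5.2).
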